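\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\fh}{\mathfrak h}
\newcommand{\sP}{\mathsf P}
\newcommand{\sT}{\mathsf T}
\newcommand{\tK}{\widetilde K}
\newcommand{\tR}{\widetilde R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lin}{\mathrm{lin}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ran}{Ran}

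\begin{document}
\title{Existence of Spontaneous Pair Creation\\ for an Interacting Dirac Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

A strong electric field is expected to make the vacuum decay, however slowly it is switched on and off. In the adiabatic limit the probability of producing a pair should be zero below a critical field strength and one above it. Pickl \cite{P} and Pickl and D\"urr \cite{PD} proved this jump for electrons and positrons which do not interact with each other. In that approximation the question reduces to the one particle Dirac equation.

The approximation is hardest to justify where the effect takes place. The level which crosses the gap holds two particles in the same small region. The kinetic energy of an emitted particle tends to zero with the switching rate, so any fixed interaction is large on that scale. Moreover the interacting vacuum is not a filled sea, and no one particle equation describes its evolution.

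Here we prove the jump for an interacting Dirac field in three space dimensions, in infinite volume and with no mean field approximation. A lattice serves as ultraviolet cutoff. The interaction is weak, repulsive and exponentially decaying, and it is kept fixed while the switching rate tends to zero. We also obtain the energy distribution of the emitted electron, and an effect which is absent without interaction: the critical coupling splits in two, and between the two values a single electron is emitted.

\subsection{The free Dirac equation on the lattice}

Let $m>0$ and let $\alpha_l,\beta$ be the Dirac matrices in the standard representation. Wilson's Dirac operator on $\ell^2(\Z^3,\C^4)$ is the Fourier multiplier
\[
D(p)=\sum_{l=1}^3\alpha_l\sin p_l+\beta M(p),\qquad M=m+\sum_l y_l,\quad y_l=1-\cos p_l .
\]
Its eigenvalues are $\pm\omega_0(p)$, where $\omega_0^2=m^2+2(m+1)\sum_l y_l+2\sum_{k<l}y_ky_l$. So $\omega_0$ is a Morse function whose only minimum is $\omega_0(0)=m$. The operator $D$ commutes with parity, $(\sP f)(x)=\beta f(-x)$, and with time reversal, $\sT f=\alpha_1\alpha_3\bar f$. Note that $\sT^2=-1$.

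\subsection{The Dirac sea with interaction}

Let $\psi(x)$ be the fermion field and $n(x)=\psi^*(x)\psi(x)-2$. Let $w:\Z^3\to[0,\infty)$ be even and exponentially decaying, with $w(0)>0$. A screened Coulomb potential is an example. The formal Hamiltonian is
\begin{equation}\label{formal}
\sum_x\psi^*(x)(D\psi)(x)+gI,\qquad I=\frac12\sum_{x,y}w(x-y)\,n(x)n(y).
\end{equation}
For small $g$ it has a unique ground state on every large torus, and these states converge as the torus grows (see Section \ref{fock}). The limit is the vacuum. In its GNS representation we denote the vacuum vector by $\Omega$, the Hamiltonian by $H_g$ and the charge by $Q$. Here $H_g\Omega=Q\Omega=0$, and an electron has $Q=1$.

\section{Spontaneous pair creation in the interacting theory}

\subsection{Formulation of the problem}

The external potential is an even function $A:\Z^3\to[0,\infty)$ of finite support. As in \cite{P} it repels electrons. We set
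\[
W=\sum_xA(x)n(x),\qquad H_{g,\mu}=H_g+\mu W .
\]
A switching factor is a function $\varphi\in C^\infty(\mathbb R)$ supported in $[-1,1]$, with $\varphi'>0$ on $(-1,0)$, $\varphi(0)=1$ and $\varphi'<0$ on $(0,1)$. For $\lambda>0$ consider
\begin{equation}\label{SE}
i\partial_t\Psi(t)=H_{g,\lambda\varphi(\ep t)}\Psi(t),
\end{equation}
and call $s=\ep t$ the macroscopic time. Let $\Psi^\ep$ be the solution which equals $\Omega$ for $s\le-1$. The probability of pair creation is
\[
p_\ep(\lambda)=1-|\la\Omega,\Psi^\ep(1/\ep)\ra|^2 .
\]

\subsection{The one particle picture}

Our only further hypothesis concerns the finite matrix
\[
\cM(E)=-A^{1/2}(D-E)^{-1}A^{1/2},
\]
which acts on spinors on the support of $A$. It is strictly decreasing in $E\in(-m,m)$, and it has a limit at $E=m$ because $\omega_0^2-m^2\ge c|p|^2$. A number $E$ in the gap is an eigenvalue of $D+\mu A$ if and only if $1/\mu$ is an eigenvalue of $\cM(E)$. Thus levels rise through the gap as $\mu$ grows, and the first one arrives at $m$ when $1/\mu$ is the largest eigenvalue of $\cM(m)$.

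\begin{defn}
We call $A$ \emph{proper} if the largest eigenvalue $1/\lambda_0$ of $\cM(m)$ is positive and twofold, and if for each of its eigenvectors $f$ we have $\sP f=-f$ and the Fourier transform of $\phi=(D-m)^{-1}A^{1/2}f$ is unbounded.
\end{defn}

Odd parity gives $|\hat\phi(p)|\le C/|p|$, so $\phi\in\ell^2$. These functions span the kernel of $D+\lambda_0A-m$. We choose an orthonormal basis $\phi_1$, $\phi_2=\sT\phi_1$ of it and define the positive numbers
\[
\bar A=\la\phi_1,A\phi_1\ra,\qquad U=\sum_{x,y}w(x-y)|\phi_1(x)|^2|\phi_1(y)|^2 .
\]

\begin{rem}
The definition corresponds to the hypotheses of \cite{P}: the critical state is normalizable, and its leading coupling to the continuum does not vanish. Multiplicity two is the least that $\sT$ allows.

The potential $A=\delta_0$ is proper for every $m$. Indeed, $\cM(m)$ is then the mean of $-(\beta M+m)/(\omega_0^2-m^2)$ over $p$. It is negative for $\beta=1$ and positive for $\beta=-1$. In the latter case the upper components of $\hat\phi$ are $\sum_l\alpha_lf\sin p_l/(\omega_0^2-m^2)$, which is unbounded. Properness is an open condition among even potentials $A\ge0$ supported in a given finite set.
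\end{rem}

\section{Existence of spontaneous pair creation}

In Lemma \ref{electron} we construct the physical electron of $H_g$. It has mass $m_g$ and, at small momenta, kinetic energy $e(p)$. A bounded operator $b^*(u)$ creates such an electron with wave function $u\in\ell^2(\Z^3,\C^2)$, and its adjoint annihilates $\Omega$.

\subsection{The Theorem}

\begin{thm}\label{main}
Let $A$ be proper. There are $\kappa,g_0>0$, and for $0<g<g_0$ two numbers $\lambda_c<\lambda_c'$ in $(\lambda_0-\kappa,\lambda_0+\kappa)$ with
\[
\lambda_c=\lambda_0+O(g),\qquad \lambda_c'-\lambda_c=gU/\bar A+o(g),
\]
such that the following holds for every switching factor as $\ep\to0$.
\begin{itemize}
\item[(a)] $p_\ep(\lambda)\to0$ for every $\lambda<\lambda_c$, and $p_\ep(\lambda)\to1$ for every $\lambda>\lambda_c$.

\item[(b)] Let $\lambda>\lambda_c$ and let $s_c<0$ solve $\lambda\varphi(s_c)=\lambda_c$. There are wave functions $v_1,v_2$ and orthonormal solutions $\Phi_1(t),\Phi_2(t)$ of \eqref{SE} of charge $-1$, all depending on $\ep$, such that for every $s>s_c$
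\[
\sup_{t\ge s/\ep}\Big\|\Psi^\ep(t)-\sum_{i=1}^2b^*\big(e^{-it(m_g+e)}v_i\big)\Phi_i(t)\Big\|\to0 .
\]
There is a constant $c_*>0$ such that for all $y\ge0$
\[
\sum_i\|1(e\ge\ep^{2/5}y)\,v_i\|^2\to\exp(-c_*y^{5/2}).
\]

\item[(c)] If $\lambda_c<\lambda<\lambda_c'$, then for every $s>s_c$ with $\lambda\varphi(s)\ge\lambda_0-\kappa$ the vector $\Phi_i(s/\ep)$ is, up to $o(1)$, a bound state of $H_{g,\lambda\varphi(s)}$. If $\lambda>\lambda_c'$, a second electron is emitted when $\lambda\varphi$ passes $\lambda_c'$: from then on $\Phi_i(t)=b^*(e^{-it(m_g+e)}v_i')\Phi'(t)+o(1)$ in the sense of (b), with a solution $\Phi'$ of charge $-2$.
\end{itemize}
\end{thm}

There is no upper bound on $\lambda$ in (a) and (b), so any number of further levels may cross the gap.

\begin{rem}
The lattice cutoff is not removed: $g_0$ depends on $m$, $A$ and $w$. Photons and the unscreened Coulomb interaction are not included. Part (c) counts the electrons emitted near the critical couplings. We do not follow the positrons as they are released at the end of the process.
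\end{rem}

\subsection{The contributions of Nenciu, Pickl and D\"urr}

Nenciu \cite{N1,N2} formulated the problem for $g=0$, treated undercritical fields, and obtained pair creation for switching factors with a jump. Smooth switching was settled in \cite{P,PD} through estimates on the generalized eigenfunctions of the continuum Dirac operator. Cornean, Jensen, Kn\"orr and Nenciu \cite{CJKN} proved the analogous result for a Wigner--Weisskopf model. All these are results on one particle equations. For the static problem there are the works of Hainzl \cite{Ha} without interaction and of Sabin \cite{Sa} in a mean field model. Adiabatic theorems for interacting lattice fermions, such as \cite{HT}, follow a gapped ground state or a small perturbation of it. In our problem the ground state of the neutral sector disappears.

The proof uses several known ideas. Stability of the gap \cite{DS} and the spectral flow \cite{BMNS,NSY} bring the vacuum into Fock space. Almost local creation operators and their use in Cook's method come from Haag--Ruelle theory, see \cite{Y,BDN} for lattice systems. The reduction in Section \ref{gef} is of Birman--Schwinger type. The ansatz in Section \ref{near} follows the contour integral method of Demkov and Osherov \cite{DO}, which yields distributions of the kind in (b) for solvable one particle models.

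Two difficulties are specific to the interacting field. First, at $g=0$ two thresholds coincide, so the state left behind by the first electron is isolated by a gap of order $g$ only. This is handled in Section \ref{critical}. Second, the emitted electron interacts with everything produced later. We show that its wave function spreads fast enough for this to be negligible, whatever the rest of the system does.

\section{Fock space formulation}\label{fock}

\begin{nota}
Constants $C,c>0$ may change from line to line. We use the maximum norm on $\Z^3$ and write $\la x\ra=1+|x|$. Rapid decay means decay faster than any power. Spin indices are suppressed. We often use \emph{Kramers' argument}: a Hermitian form on $\C^2$ which is invariant under an antiunitary map of square $-1$ is a multiple of the scalar product. On Fock space $\sT^2=(-1)^Q$.
\end{nota}

The Foldy--Wouthuysen matrix $\cU=(\omega_0+\beta D)/\sqrt{2\omega_0(\omega_0+M)}$ is unitary and analytic in $p$. It commutes with $\sP$ and $\sT$, and $\cU D\cU^*=\beta\omega_0$. The operator $a^*(u)=\psi^*(\cU^*(u,0))$ creates a free electron. In terms of the fields $\cU\psi$ the free vacuum is a product over the sites. All notions of locality below refer to these fields.

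Let $\mathcal F$ be the free Fock space, $\Omega$ its vacuum, and $N$ the number of electrons plus positrons. Then $mN\le H_0\le CN$. Let $\rho$ be the operator giving the largest $|x|$ at which a particle is present, with $\rho\Omega=0$. Put $\cS=\bigcap_k\operatorname{Dom}(\rho^k)$. Since $N\le C(\rho+1)^3$, we have $\cS\subset\operatorname{Dom}(N)$.

An operator $B$ is \emph{almost local} if its distance from the algebra of $\Lambda_r=\{|x|\le r\}$ decays rapidly in $r$. The norm and the constants in this decay are the seminorms of $B$. Bounds and derivatives of almost local operators are meant in all seminorms. We write $B_x$ for the translate of $B$. All operators considered have a definite charge.

\begin{lem}\label{loc}
Let $v$ and $B$ be almost local.
\begin{itemize}
\item[(a)] If $v\Omega=v^*\Omega=0$, then
\[
\sum_x\la x\ra^k|\la\Psi,v_x\Phi\ra|\le C\|(\rho+1)^k\Phi\|\,\|N\Psi\|,\qquad
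\Big\|\sum_xf(x)v_x\Phi\Big\|\le C\|f\|_\infty\|N\Phi\| .
\]
\item[(b)] If $B$ has odd charge, then $\|\sum_xf(x)B_x\|\le C\|f\|_2$.
\item[(c)] There is a continuous linear map $\Op$ from $\cS$ to the almost local operators with $\Op(\Psi)\Omega=\Psi$ and $\Op(\Psi)^*\Omega=\la\Psi,\Omega\ra\Omega$. It respects $Q$, $\sP$ and $\sT$.
\item[(d)] If $v\Omega=0$ and $\Phi\in\cS$, then $v_x\Phi$ decays rapidly in $\cS$ as $|x|\to\infty$.
\end{itemize}
The constants in (a) and (b) are bounded by seminorms of $v$ and $B$.
\end{lem}

\begin{proof}
(a) Let $q_r$ project onto the states with at least one particle in $\Lambda_r$, and let $v^{(r)}$ be the conditional expectation of $v$ on $\Lambda_r$. The norm $\|v^{(r)}(1-q_r)\|=\|v^{(r)}\Omega\|$ decays rapidly, and the same holds for the adjoint. Taking differences of the operators $q_rv^{(r)}q_r$ we get
\begin{equation}\label{dec}
v=\sum_rv^r,\qquad v^r=q_rv^rq_r,
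\end{equation}
where $v^r$ is supported in $\Lambda_r$ and $\|v^r\|$ decays rapidly. Note that $\sum_x(q_r)_x\le|\Lambda_r|N$, and that $|x|\le\rho+r$ on the range of $(q_r)_x$. For the components with $N=n$ and $N=n'$, Schwarz's inequality gives
\[
\sum_x\la x\ra^k|\la\Psi_{n'},v^r_x\Phi_n\ra|\le\|v^r\|(r+1)^k|\Lambda_r|\sqrt{nn'}\,\|(\rho+1)^k\Phi_n\|\,\|\Psi_{n'}\| .
\]
Only $|n-n'|\le4|\Lambda_r|$ contributes. Summation over $n,n',r$ gives the first bound. The second follows from the first for $v^*$ and $k=0$.

(b) The anticommutator of the sum with its adjoint has norm at most $\|f\|_2^2\sum_x\|\{B_x,B^*\}\|$.

(c) Take the sum over $r$ of the operators $|1(\rho=r)\Psi\ra\la\Omega|$, each regarded as an element of the algebra of $\Lambda_r$.

(d) The vector $v_x\Phi$ is the graded commutator of $v_x$ and $\Op(\Phi)$ applied to $\Omega$, so its norm decays rapidly. Its seminorms in $\cS$ grow at most polynomially. The claim follows by interpolation.
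\end{proof}

\subsection{The interacting vacuum}

We use two known theorems.

\emph{Stability of the gap} \cite{DS}. For small $|g|$ the Hamiltonian \eqref{formal} on a large torus has a simple ground state and a gap of at least $m/2$, uniformly in the size of the torus.

\emph{Spectral flow} (\cite{BMNS}; see \cite{NSY} for fermions and \cite{HT} for the limit of tori). Under this gap condition the ground states converge to the state $B\mapsto\la\Omega,\theta_g(B)\Omega\ra$. The automorphisms $\theta_g$, with $\theta_0=\mathrm{id}$, form a flow in $g$ whose generator is the sum of the translates of an almost local operator. They preserve almost locality, and $\theta_g(B)$ is $C^1$ in $g$ for almost local $B$. By construction they commute with translations, gauge transformations, $\sP$ and $\sT$.

Hence the representation of the interacting vacuum can be realized on $\mathcal F$, with vacuum vector $\Omega$ and with $B$ acting as $\theta_g(B)$. From now on we do so. Then $H_{g,\mu}=H_g+\mu W_g$ with $W_g=\theta_g(W)$.

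\begin{lem}\label{dress}
On $\operatorname{Dom}(N)$ we have $H_g=H_0+\sum_x(v_g)_x$. Here $v_g=v_g^*$ is almost local and $C^1$ in $g$, $v_g\Omega=0$ and $v_0=0$. The iterated commutators of $H_{g,\mu}$ with $\rho$ are bounded relative to $N+1$. In each charge sector, the resolvents and $C_c^\infty$ functions of $H_{g,\mu}$ map $\cS$ to $\cS$. As such maps they are $C^1$ in $g$ and smooth in $\mu$.
\end{lem}

\begin{proof}
We average the energy density in time, as in \cite[Appendix D]{Ki}. Write \eqref{formal} as the sum of the translates of a self-adjoint density $d_g$ which is invariant under $\sP$ and $\sT$. Let $d_g(t)$ be its time evolution, and put $\bar d_g=\int k(t)d_g(t)\,dt$. Here $k$ is a real even Schwartz function with $\int k=1$ and $\operatorname{supp}\hat k\subset(-m/2,m/2)$. By the Lieb--Robinson bound \cite{NSY} and Duhamel's formula, the seminorms of $d_g(t)$ and of its $g$-derivatives grow polynomially in $t$. So $\bar d_g$ is almost local and $C^1$ in $g$.

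The translates of $\bar d_g$ generate the same derivation as those of $d_g$. Because of the gap, $\Omega$ is an eigenvector of $\theta_g(\bar d_g)$. Let $v_g$ be $\theta_g(\bar d_g)-\bar d_0$ minus its vacuum expectation. By Lemma \ref{loc}(a), $H_0+\sum_x(v_g)_x$ is self-adjoint on $\operatorname{Dom}(N)$ for small $g$. It agrees with $H_g$ on the vectors $B\Omega$ with $B$ almost local. These form a core of $H_g$, since they are dense and invariant under the dynamics.

The operator $H_0$ is also a sum of translates of the kind in Lemma \ref{loc}(a). In \eqref{dec} the operator $\sum_xv^r_x$ changes $\rho$ by at most $2r$, and an operator supported in $\Lambda_r$ changes $\rho$ by at most $r$. By Bernstein's inequality each commutator with $\rho$ therefore costs at most a factor $2r$. This proves the commutator bounds. The last assertion follows from the resolvent identity and the Helffer--Sj\"ostrand formula.
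\end{proof}

\subsection{The physical electron}

A dot denotes the derivative in $g$ at $g=0$. Fix a real, even, smooth function $\chi(p)$ which is supported in $\{\omega_0<2m\}$ and equals one near $p=0$.

\begin{lem}\label{electron}
For small $g$ there are a number $m_g$, a smooth even Morse function $e\ge0$ which vanishes only at $p=0$, and almost local operators $b^*,r$ of charge one, all $C^1$ in $g$, with the following properties. The operator $b^*$ transforms under $\sP$ and $\sT$ like $a^*(\delta_0)$. For $b^*(u)=\sum_xu(x)b^*_x$ we have $b(u)\Omega=0$, $\|b^*(u)\Omega\|=\|\chi u\|$ and
\begin{equation}\label{comm}
[H_g,b^*(u)]=b^*\big((m_g+e)u\big)+\sum_xu(x)r_x,\qquad r\Omega=r^*\Omega=0 .
\end{equation}
At $g=0$ we have $m_g=m$, $e=\omega_0-m$, $b^*(u)=a^*(\chi u)$ and $r=0$. The compression of $\sum_x\dot v_x$ to the one electron states is a Fourier multiplier with value $\dot m$ at $p=0$.
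\end{lem}

\begin{proof}
Consider the subspace on which $Q=1$ and the total momentum $p$ satisfies $\omega_0(p)<2m$. There $H_0\le2m$ on the one electron states and $H_0\ge3m$ on their complement. Let $F\in C_c^\infty(\mathbb R)$ be one on $[0,9m/4]$ and zero above $11m/4$. On this subspace $F(H_g)$ is a projection within $O(g)$ of $F(H_0)$. So its range is the image of the one electron states, and it has two dimensional fibres over $p$.

Take a cutoff $\tilde\chi$ like $\chi$, equal to one near $\operatorname{supp}\chi$. The two vectors $y=\tilde\chi(p)F(H_g)a^*(\delta_0)\Omega$ lie in $\cS$ by Lemma \ref{dress}. Their scalar products with the translates of $y$ and of $H_gy$ decay rapidly. The Fourier transforms of these scalar products are smooth Hermitian $2\times2$ matrices. Since $\sP\sT$ preserves $p$, Kramers' argument shows that they are scalars $Z(p)$ and $Z(p)\omega_g(p)$, and these are even by parity.

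Near $\operatorname{supp}\chi$ we have $Z=1+O(g)$ and $\omega_g=\omega_0+O(g)$ in $C^\infty$, and $H_g$ acts on the fibres as $\omega_g(p)$. Put $m_g=\omega_g(0)$. Let $e=\omega_g-m_g$ on $\operatorname{supp}\chi$, and join this function to $\omega_0-m$ with a fixed even cutoff. Define
\[
b^*=a^*(\chi\delta_0)+\Op\big(\chi Z^{-1/2}y-a^*(\chi\delta_0)\Omega\big),
\]
and define $r$ by \eqref{comm} with $u=\delta_0$. Then $b^*\Omega=\chi Z^{-1/2}y$, which gives $r\Omega=0$. From $b\Omega=0=H_g\Omega$ we get $r^*\Omega=0$. The formula for $\dot m$ is first order perturbation theory for $\omega_g(p)$.
\end{proof}

\section{The critical bound states}\label{critical}

\subsection{First order in the interaction}

Choose $E_0<m$ so close to $m$ that, for all $E\in[E_0,m)$, exactly two eigenvalues of $\cM(E)$ lie above $1/\lambda_0$ and the others lie below. Then $D+\lambda_0A$ has no spectrum in $[E_0,m)$, and two of its levels have crossed $E_0$ while the coupling grew to $\lambda_0$. Let $\fh_>$ be its spectral subspace above $E_0$, and let $h\ge0$ be the restriction of $D+\lambda_0A-m$ to $\fh_>$.

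The projection onto $\fh_>$ differs from the free one by a trace class operator. By the theorem of Shale and Stinespring \cite[Chapter 10]{Th}, filling all levels below $E_0$ gives a vector $\Omega_0\in\mathcal F$. Its charge is $-2$. Define
\[
\cK=H_{g,\mu}-m_gQ-c_0,\qquad \cK^0=H_{0,\lambda_0}-mQ-c_0,
\]
with $c_0$ chosen so that $\cK^0\Omega_0=0$.

For $j=0,1,2$ let $\cH_j$ be the sector $Q=j-2$. It contains the space $\bigwedge^j\fh_>$ of $j$ particles on top of $\Omega_0$. On that space $\cK^0$ is the second quantization of $h$, and on its complement $\cK^0\ge m-E_0$. Let $\Pi_i$ project onto the part of $\bigwedge^j\fh_>$ with exactly $i$ particles in $\ker h$. The kernel of $\cK^0$ in $\cH_j$ is $\cN_j=\Ran\Pi_j$. Its dimension is $1,2,1$ for $j=0,1,2$.

In this section $\delta=g+|\mu-\lambda_0|$, and $o(1)$ refers to $\delta\to0$.

\begin{lem}\label{first}
There are linear functions $\nu_i$ of $(g,\mu-\lambda_0)$ and a real constant $c_1$ with
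\[
\nu_1-\nu_0=\Delta:=\bar A(\mu-\lambda_0)+c_1g,\qquad \nu_2-\nu_1=\Delta+gU,
\]
such that on each $\cH_j$
\[
\pm\Big(\cK-\cK^0-\sum_{i\le j}\nu_i\Pi_i\Big)\le o(1)\,(\cK^0+\delta).
\]
\end{lem}

\begin{proof}
Up to an error which is $o(\delta)$ relative to $\cK^0+1$,
\[
\cK-\cK^0=(\mu-\lambda_0)W+g\dot\cK,\qquad \dot\cK=\sum_x\dot v_x+\lambda_0\dot W-\dot mQ .
\]
Let $T$ be $W$ or $\dot\cK$. Its compression to $\cN_i$ is a number $\la T\ra_i$. Put $\nu_i=(\mu-\lambda_0)\la W\ra_i+g\la\dot\cK\ra_i$.

\emph{Step 1.} Let $S_\eta=1(0<h\le\eta)$. Since $A$ has finite rank, $\|AS_\eta\|\to0$ as $\eta\to0$. Therefore
\begin{equation}\label{slow}
\|(D-m)S_\eta\|\to0 .
\end{equation}
So, up to a vanishing error, the vectors in $\Ran S_\eta$ are free electron states with momenta in a shrinking ball. In particular $\|S_\eta\|_{\ell^2\to\ell^\infty}\to0$. We claim that for $S=1(\cK^0\le\eta)$
\begin{equation}\label{add}
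\Big\|S\Big(T-\sum_i\la T\ra_i\Pi_i\Big)S\Big\|\to0\qquad(\eta\to0).
\end{equation}

By \eqref{dec} we may replace $\dot v$, $W$ and $\dot W$ by polynomials in finitely many fields, with the same symmetries, at the cost of an arbitrarily small error relative to $N+1$. Normal order these polynomials with respect to $\Omega_0$. The compression of $T$ to $\bigwedge^j\fh_>$ is then the sum of a constant, a one body operator $t$ and a two body operator $t'$, none of which depends on $j$.

The kernel of $t'$ is bounded, and it vanishes unless all four arguments are within a fixed distance. Hence $\|t'(1\otimes S_\eta)\|\le C\|S_\eta\|_{\ell^2\to\ell^\infty}\to0$. The two point functions of $\Omega_0$ and $\Omega$ differ by a compact operator, so $t$ is a convolution plus a compact operator. For $T=W$ the convolution is absent. For $T=\dot\cK$ its electron block vanishes at $p=0$ up to the small error, by Lemma \ref{electron} and the term $-\dot mQ$. By \eqref{slow}, $S_\eta tS_\eta$ is negligible. So is $t$ between $\ker h$ and $\Ran S_\eta$, because $S_\eta\to0$ strongly. Only the constant and the matrix elements inside $\ker h$ remain. This is \eqref{add}.

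\emph{Step 2.} Let $B=\cK-\cK^0-\sum\nu_i\Pi_i$ and $\eta=\sqrt\delta$. Then $\|SBS\|=o(\delta)$. Also $\|B(\cK^0+1)^{-1}\|\le C\delta$ and $1-S\le\cK^0/\eta$. So the other blocks of $B$ are bounded as forms by $C\delta^{1/4}(\cK^0+\delta)$. This proves the inequality.

\emph{Step 3.} Clearly $\la W\ra_i=\la W\ra_0+i\bar A$. It remains to show that the second difference of $\la\dot\cK\ra_i$ is $U$. For almost local $B$ we have $[H_{g,\lambda_0},\theta_g(B)]=\theta_g([H_{0,\lambda_0}+gI,B])$, the commutator with $I$ being taken term by term. Differentiation at $g=0$ gives
\[
[\dot\cK+\dot mQ,B]+[\cK^0,\dot\theta(B)]=\dot\theta([\cK^0,B])+[I,B].
\]
By Lemma \ref{loc}(b) this extends, in the weak sense, to products of fields $\psi^*(f)$ with $f\in\ell^2$. Let $B$ be $\psi^*(\phi_1)$, $\psi^*(\phi_2)$ or their product. Then $[\cK^0,B]=0$ and $B^*B\Omega_0=\Omega_0$. The matrix element between $B\Omega_0$ and $\Omega_0$ gives
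\[
\la\dot\cK\ra_i-\la\dot\cK\ra_0+i\dot m=\la B\Omega_0,[I,B]\Omega_0\ra,
\]
where $i$ is the number of factors in $B$. By Wick's theorem the second difference of the right hand side is the direct term $U$ minus an exchange term. The exchange term vanishes, since $\phi_1(x)\perp\phi_2(x)$ in $\C^4$ for every $x$.
\end{proof}

\subsection{The emission channel}

We study the passage from $\cH_j$ to $\cH_{j-1}$ plus one electron, for $j=1,2$. The coupling $\mu$ varies in
\[
\cI_1=[\lambda_0-\kappa,\lambda_0+\kappa],\qquad \cI_2=\{\mu\in\cI_1:\Delta\le-gU/2\},
\]
respectively. We first choose $\kappa$ small and then $g_0$ small compared to $\kappa$. On $\cI_2$ we have $-\Delta\ge c\delta$.

By Lemma \ref{first} and the min-max principle, for $\mu\in\cI_j$ the bottom of the spectrum of $\cK$ in $\cH_{j-1}$ is an eigenvalue $F(\mu)=\nu_{j-1}+o(\delta)$. It is separated from the rest of the spectrum by at least $c\delta$, and its eigenspace is within $o(1)$ of $\cN_{j-1}$. For $j=2$ the eigenvalue does not split, by Kramers' argument. Project a fixed orthonormal basis $\Phi_i^0$ of $\cN_{j-1}$ onto this eigenspace and orthonormalize. We obtain a basis $\Phi_i=\Phi_i^0+o(1)$ which is smooth in $\mu$ with values in $\cS$.

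Let $\fh$ be the sum of $\dim\cN_{j-1}$ copies of $\ell^2(\Z^3,\C^2)$. Define
\[
J:\fh\to\cH_j,\quad Ju=\sum_ib^*(u_i)\Phi_i,\qquad K=(\cK-F)|_{\cH_j},\qquad \tK=K+JJ^* .
\]
By Lemma \ref{loc}(b), $\|J-J_0\|=o(1)$, where $J_0u=\sum_ia^*(\chi u_i)\Phi_i^0$. By \eqref{comm},
\begin{equation}\label{KJ}
KJ=Je+R,\qquad Ru=\sum_{i,x}u_i(x)\big(r_x+\mu[W_g,b_x^*]\big)\Phi_i .
\end{equation}
Let $\cH_j^+$ be the part of $\cH_j$ with the same parity as $\cN_j$. Since $\phi_1,\phi_2$ are odd, $J$ maps odd functions into $\cH_j^+$ and even functions into its complement. We call an operator on $\fh$ \emph{localized} if its kernel decays rapidly in $|x|+|y|$.

\begin{lem}\label{channel}
$R$ maps polynomially bounded sequences into $\cS$, $J^*$ maps $\cS$ into rapidly decaying sequences, and $L=J^*J-\chi^2$ is localized. These maps are continuous and depend smoothly on $\mu$. Moreover $R:\fh\to\cH_j$ is compact.
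\end{lem}

\begin{proof}
Lemma \ref{loc}(d), applied to $r$ and to $b$, gives the claims on $R$ and $J^*$, since $[W_g,b_x^*]$ decays rapidly. The kernel of $J^*J$ is
\[
\la\Phi_{i'},\{b_y,b_x^*\}\Phi_i\ra-\la b_x\Phi_{i'},b_y\Phi_i\ra .
\]
The second term is localized. The anticommutator is almost local around $x$ and decays rapidly in $x-y$. Replace each $\Phi_i$ by $1(\rho\le|x|/2)\Phi_i$ and use that $\Omega$ is a product state. Up to a localized error, the first term becomes $\delta_{ii'}\la\Omega,b_yb_x^*\Omega\ra$, which is the kernel of $\chi^2$.
\end{proof}

The bounds in Lemma \ref{channel} are not uniform in $g$. The next lemma contains the uniform information we need.

\begin{lem}\label{tight}
Let $\mu\in\cI_j$.
\begin{itemize}
\item[(a)] The essential spectrum of $\tK$ lies in $[c\delta,\infty)$, and that of $K$ in $[0,\infty)$.
\item[(b)] Let $\Psi\in\cH_j^+$ be a unit vector with $K\Psi=E\Psi$, $E\le0$, and put $f=R^*\Psi$. Then
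\[
|\widehat{J^*\Psi}(p)|\le C/|p|,\qquad \operatorname{dist}(\Psi,\cN_j)=o(1),\qquad |\nabla\hat f(0)|\ge c .
\]
\end{itemize}
\end{lem}

\begin{proof}
From \eqref{slow} we get the following fact.
\begin{itemize}
\item[$(*)$] If $\Psi_n\in\Ran\Pi_{j-1}$ is bounded and $\la\Psi_n,\cK^0\Psi_n\ra\to0$, then $\Psi_n-J_0u_n\to0$ for a bounded sequence $u_n$ whose Fourier transforms are supported in balls shrinking to $0$.
\end{itemize}

(a) It follows that $\cK^0+J_0J_0^*+\sum_{i\ne j-1}\Pi_i\ge c$. Otherwise there would be unit vectors as in $(*)$ with $J_0^*\Psi_n\to0$, and then $1=\la u_n,J_0^*\Psi_n\ra+o(1)\to0$. Lemma \ref{first} gives
\begin{equation}\label{low}
K\ge\tfrac12\cK^0+c\delta\sum_{i<j-1}\Pi_i-C\delta\,\Pi_j-o(\delta).
\end{equation}
Since $JJ^*\ge\delta JJ^*\ge\delta J_0J_0^*-o(\delta)$, we obtain $\tK+C\delta\,\Pi_j\ge c\delta$. As $\Pi_j$ has finite rank, the claim on $\tK$ follows.

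Let $\Psi_n$ be a singular Weyl sequence for $K$ at some $E<0$. By \eqref{KJ} and the compactness of $R$, $(e-E)J^*\Psi_n\to0$. So $J^*\Psi_n\to0$, and $\Psi_n$ is a singular Weyl sequence for $\tK$ at $E$. This is impossible.

(b) We first bound the size of $\Phi_i$. By Kramers' argument the compression of $\rho$ to the span of the $\Phi_i$ is a number $\bar\rho$. The gap and Lemma \ref{dress} give
\[
c\delta\,\|(\rho-\bar\rho)\Phi_i\|^2\le\la\rho\Phi_i,(\cK-F)\rho\Phi_i\ra=\tfrac12\la\Phi_i,[\rho,[\cK,\rho]]\Phi_i\ra\le C .
\]
Since $\Phi_i$ is close to $\Phi_i^0$, we have $\|1(\rho\le C)\Phi_i\|\ge1/2$. Hence $\bar\rho\le C\delta^{-1/2}$ and $\|\rho\Phi_i\|\le C\delta^{-1/2}$. Now $r=O(g)$ and $\|N\Psi\|\le C$, so Lemma \ref{loc}(a) yields
\begin{equation}\label{rsmall}
\sum_x\la x\ra\,|\la\Psi,r_x\Phi_i\ra|\le Cg\delta^{-1/2}\le C\sqrt g .
\end{equation}
The other term of $R$ decays rapidly, uniformly in $g$. Thus $\sum_x\la x\ra|f(x)|\le C$. As $f$ is odd, $|\hat f(p)|\le C|p|$. By \eqref{KJ}, $(e-E)J^*\Psi=-f$, and the first claim follows.

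By \eqref{low}, $\la\Psi,\cK^0\Psi\ra\le C\delta$. Apply $(*)$ to $\Pi_{j-1}\Psi$ along any sequence with $\delta\to0$. Then $\|\Pi_{j-1}\Psi\|^2=\la u_n,J^*\Psi\ra+o(1)$. This tends to zero because $1/|p|$ is square integrable. For $j=2$, Lemma \ref{first} also gives
\[
0=\operatorname{Re}\la\Pi_0\Psi,(K-E)\Psi\ra\ge(\nu_0-\nu_1)\|\Pi_0\Psi\|^2-o(\delta),
\]
so $\Pi_0\Psi=o(1)$. The second claim follows.

Write $\Psi=\Psi^0+o(1)$ with a unit vector $\Psi^0\in\cN_j$. There are $\phi^{(i)}\in\ker h$ with $\sum_i\|\phi^{(i)}\|^2=j$ and $\la\psi^*(u)\Phi_i^0,\Psi^0\ra=\la u,\phi^{(i)}\ra$ for all $u$. By \eqref{rsmall}, in the norm $\sum_x\la x\ra|\cdot|$ the function $f_i$ is within $o(1)$ of
\[
f_i^0=\lambda_0\chi\,[\cU A\phi^{(i)}]_+=-\chi\,(\omega_0-m)[\cU\phi^{(i)}]_+ .
\]
Here $[\,\cdot\,]_+$ denotes the upper components. The lower components of $\cU\phi^{(i)}$ have a smooth Fourier transform. So $\nabla\hat f_i^0(0)=0$ would make $\hat\phi^{(i)}$ bounded, and properness then forces $\phi^{(i)}=0$. Compactness of the unit sphere of $\cN_j$ gives the third claim.
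\end{proof}

\subsection{The critical couplings}

From now on $K$ and $\tK$ are restricted to $\cH_j^+$, and $\fh$ to odd functions.

\begin{lem}\label{crit}
There is an interior point $\mu_j$ of $\cI_j$ with the following properties.
\begin{itemize}
\item[(a)] For $\mu\in\cI_j$ with $\mu<\mu_j$, the negative spectrum of $K$ is a single eigenvalue $E(\mu)\le-\bar A(\mu_j-\mu)/2$ of multiplicity $\dim\cN_j$. As $\mu\uparrow\mu_j$ its projection converges in norm to the projection onto $\ker K(\mu_j)$.
\item[(b)] At $\mu_j$ the operator $\tK$ is positive and invertible, and the compression of $\partial_\mu K$ to $\ker K$ is a positive number.
\item[(c)] $\mu_j=\lambda_0+O(g)$ and $\mu_1-\mu_2=gU/\bar A+o(g)$.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma \ref{tight} the negative spectrum is discrete, and the eigenvalues $E\le0$ have total multiplicity at most $\dim\cN_j$. For $j=1$ every multiplicity is even. So there is at most one such eigenvalue, and its multiplicity is $\dim\cN_j$. Its eigenvectors are close to $\cN_j$, so Lemma \ref{first} gives
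\begin{equation}\label{two}
E\ge\nu_j-\nu_{j-1}-o(\delta),\qquad\text{while always}\quad \inf\operatorname{spec}K\le\nu_j-\nu_{j-1}+o(\delta).
\end{equation}
The second bound comes from a trial vector in $\cN_j$. Thus $K$ has negative spectrum at the left end of $\cI_j$. At the right end $\nu_j-\nu_{j-1}\ge c\delta$, so there it has no eigenvalue $E\le0$. Let $\mu_j$ be the smallest point of $\cI_j$ at which $K\ge0$.

Let $\mu\uparrow\mu_j$ along a sequence, with normalized eigenvectors $\Psi_n$. Pass to a weakly convergent subsequence. The eigenvalues tend to zero and $R^*\Psi_n$ converges in $\ell^1$. By dominated convergence with the bound $C/|p|$, $J^*\Psi_n$ converges in norm. Hence $\tK(\mu_j)\Psi_n$ converges in norm. So does $\Psi_n$, because $\tK(\mu_j)$ is Fredholm. This proves the convergence in (a). It also shows that $\ker K(\mu_j)\ne0$, so $\mu_j$ is an interior point.

On the eigenspace, $\partial_\mu K=W_g-F'$ compresses to the number $\la W\ra_j-\la W\ra_{j-1}+o(1)=\bar A+o(1)$. This completes (a) and proves the last part of (b). A vector $\Psi$ in the kernel of $\tK(\mu_j)\ge0$ satisfies $K\Psi=0$ and $J^*\Psi=0$, hence $R^*\Psi=0$. By Lemma \ref{tight}(b) it is zero. With Lemma \ref{tight}(a) this gives (b).

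Finally, \eqref{two} shows $\nu_j-\nu_{j-1}=o(\delta)$ at $\mu_j$. This gives first $\delta=O(g)$ and then (c).
\end{proof}

We set $\lambda_c=\mu_2$ and $\lambda_c'=\mu_1$.

\section{Generalized eigenfunctions}\label{gef}

From here on $g$, $j$ and $\lambda>\mu_j$ are fixed, and constants may depend on them. We put $\mu(s)=\lambda\varphi(s)$ and shift the origin of time so that $\mu(0)=\mu_j$ and $\mu'(0)>0$. By Lemma \ref{crit} the compression of $\partial_sK$ to $\ker K(0)$ is a number $\alpha>0$.

We now reduce the problem to an operator on $\fh$. For real $s,E$ near zero put $\tau_E=(e+\chi^2-E)^{1/2}$, a smooth positive function of $p$, and
\[
Y(s,E)=(\tK-E)^{-1}J\tau_E,\qquad \cD(s,E)=\tau_E\big(1-J^*(\tK-E)^{-1}J\big)\tau_E .
\]
For a function of $(s,E)$, the subscripts $0,s,E$ denote its value and its partial derivatives at $(0,0)$. The subscript ``lin'' denotes its Taylor polynomial of first order.

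\begin{lem}\label{reduce}
\begin{itemize}
\item[(a)] $(K-E)Y=J\tau_E^{-1}\cD$ and $\cD=e-E+V(s,E)$, where $V$ is self-adjoint, localized and smooth in $(s,E)$.
\item[(b)] $Y_0$ maps $\ker\cD_0$ bijectively onto $\ker K(0)$, with inverse $\tau_0^{-1}J^*$. For $u,u'\in\ker\cD_0$ with images $\Psi,\Psi'$,
\[
\la u',(V_E-1)u\ra=-\la\Psi',\Psi\ra,\qquad \la u',V_su\ra=\alpha\la\Psi',\Psi\ra .
\]
\end{itemize}
\end{lem}

\begin{proof}
The first identity follows from $K=\tK-JJ^*$. Put $\tR=R+JL$. By \eqref{KJ}, $(\tK-E)J=J\tau_E^2+\tR$. Hence
\begin{equation}\label{Y}
Y=\big(J-(\tK-E)^{-1}\tR\big)\tau_E^{-1}.
\end{equation}
Using this formula and its adjoint we find
\[
J^*(\tK-E)^{-1}J=(\chi^2+L)\tau_E^{-2}-\tau_E^{-2}\big(J^*\tR-\tR^*(\tK-E)^{-1}\tR\big)\tau_E^{-2}.
\]
By Lemma \ref{channel} every term except $\chi^2\tau_E^{-2}$ is localized. This gives (a).

At $s=0$, the equation $K\Psi=0$ is equivalent to $\Psi=\tK^{-1}JJ^*\Psi$. This gives the bijection, with $J^*\Psi=\tau_0u$. Between vectors of the kernel the derivatives of $\tau_E$ do not contribute, and $\la u',\partial_E\cD\,u\ra=-\la Y_0u',Y_0u\ra$. With a prime on operators for $\partial_s$,
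\[
\la u',\partial_s\cD\,u\ra=\la\Psi',(\tK'-J'J^*-JJ'^*)\Psi\ra=\la\Psi',K'\Psi\ra .\qedhere
\]
\end{proof}

Let $X$ be the space of odd $f$ with $\la x\ra^kf\in\fh$, for a fixed large $k$, and let $X^*$ be its dual. We need the resolvent $G(E)=(e-E-i0)^{-1}:X\to X^*$ for small $E$. By the Morse lemma, for $f,f'\in X$ and small $y>0$ the spectral density $\la f',\delta(e-y)f\ra$ is $y^{3/2}$ times a $C^3$ function. Call the value of that function at zero $\la f',G_2f\ra/\pi$. The form $\la f,G_2f\ra$ is a positive definite quadratic form in $\nabla\hat f(0)$. Taking the Cauchy transform of the density gives
\begin{equation}\label{G}
G(E)=G_0+EG_1+iE^{3/2}G_2+O(E^2),\qquad \la f',G_1f\ra=\la G_0f',G_0f\ra .
\end{equation}
Here $G_0=e^{-1}$ maps $X$ into $\fh$. Powers of $E$ are boundary values from the upper half plane, so $iE^{3/2}$ is real for $E<0$. A Morse function in three dimensions has a bounded density of states. Therefore
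\begin{equation}\label{dens}
\la f,\delta(e-y)f\ra\le C\min(1,y^{3/2})\,\|f\|_X^2\qquad(y>0).
\end{equation}

The next lemma finds, for each small real energy, a complex time $z(E)$ at which there is an outgoing solution, up to second order.

\begin{lem}\label{sturm}
There is $\gamma>0$ with the following property. Let $\Psi_c\in\ker K(0)$ be a unit vector, $u_0=\tau_0^{-1}J^*\Psi_c$ and $f_0=eu_0$. Then $\la f_0,G_2f_0\ra=\gamma$. There are $f_1,f_2\in X$, linear in $\Psi_c$, such that
\[
z(E)=\frac{E+i\gamma E^{3/2}}{\alpha},\qquad f(E)=f_0+Ef_1+iE^{3/2}f_2,\qquad u(E)=G(E)f(E)
\]
satisfy $\|\cD_\lin(z(E),E)\,u(E)\|_X\le CE^2$.
\end{lem}

\begin{proof}
We have $f_0=-V_0u_0=-\tau_0^{-1}R^*\Psi_c\in X$. The form $\Psi_c\mapsto\la f_0,G_2f_0\ra$ is invariant under $\sT$, so it equals $\gamma\|\Psi_c\|^2$. Lemma \ref{tight}(b) gives $\gamma>0$.

The expression to be estimated is $f(E)+(V_0+zV_s+EV_E)G(E)f(E)$. Insert \eqref{G}. The term of order zero vanishes. The terms of order $E$ and $E^{3/2}$ vanish if
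\begin{align*}
(1+V_0G_0)f_1&=-V_0G_1f_0-(V_E+\alpha^{-1}V_s)u_0,\\
(1+V_0G_0)f_2&=-V_0G_2f_0-\gamma\alpha^{-1}V_su_0 .
\end{align*}
The operator $V_0G_0$ is compact on $X$. So these equations are solvable if the right hand sides are annihilated by all $u'\in X^*$ with $u'=-G_0V_0u'$. Such a $u'$ lies in $\fh$, hence in $\ker\cD_0$. Put $f'=-V_0u'$ and $\Psi'=Y_0u'$. By \eqref{G} and Lemma \ref{reduce}(b) the two pairings are
\[
\la u',(1-V_E-\alpha^{-1}V_s)u_0\ra=0,\qquad \la f',G_2f_0\ra-\gamma\la\Psi',\Psi_c\ra=0 .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}

We keep the notation of Section \ref{gef}. Now $o(1)$ refers to $\ep\to0$. The theorem will follow from the next lemma.

\begin{lem}\label{emit}
Fix $s_-<0$ with $\mu(s_-)\in\cI_j$. Let $\Psi(t)$ solve \eqref{SE} and be a normalized ground state of $\cH_j^+$ at $s=s_-$. Then there are $t_f>0$ with $\ep t_f\to0$ and $v\in\fh$ such that
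\begin{gather}
\sup_{t\ge t_f}\Big\|\Psi(t)-\sum_ib^*\big(e^{-it(m_g+e)}v_i\big)\Phi_i(t)\Big\|\to0,\label{out}\\
\|1(e\ge\ep^{2/5}y)\,v\|^2\to\exp\Big(-\frac{4\gamma}{5\alpha}\,y^{5/2}\Big)\qquad(y\ge0).\label{law}
\end{gather}
Here $\Phi_i(t)$ is the solution of \eqref{SE} which at time $t_f$ equals the vector $\Phi_i$ belonging to $\mu_j$. The convergence is uniform in the initial state.
\end{lem}

In $\cH_j^+$ we may replace the Hamiltonian by $K(s)$, which changes solutions only by a phase. We use the scales
\[
\sigma=\ep^{7/18},\qquad \Theta=\sigma\ep^{-1/2},\qquad t_i=-T_0\ep^{-1/2},\qquad t_f=\frac{4\sigma}{\alpha\ep},
\]
where $T_0$ is a large constant. All that matters about $\sigma$ is $\ep^{2/5}\ll\sigma\ll\ep^{3/8}$, with a power of $\ep$ to spare.

\subsection{Control of $\Psi(t)$ for $t\le t_i$}

Consider an eigenvalue at distance at least $d(s)$ from the rest of the spectrum, where $d\le1$. The usual integration by parts bounds the error in the adiabatic theorem by $C\ep(\sup d^{-2}+\int d^{-3}ds)$, see \cite{JRS}. By Lemma \ref{crit}(a) we may take $d(s)=c|s|$, and the eigenprojections converge as $s\uparrow0$. Therefore
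\begin{equation}\label{before}
\Psi(t_i)=\Psi_c+O(T_0^{-2})+o(1)
\end{equation}
with a unit vector $\Psi_c\in\ker K(0)$. This vector may depend on $\ep$. The following construction is linear in $\Psi_c$, so all estimates are uniform in it.

\subsection{Control of $\Psi(t)$ for $t_i\le t\le t_f$}\label{near}

Let $\zeta\in C_c^\infty(-2,2)$ be one on $[-1,1]$, with $0\le\zeta\le1$. Put
\[
S(E)=\int_0^Ez=\frac{E^2}{2\alpha}+\frac{2i\gamma}{5\alpha}E^{5/2},\qquad
\xi(E)=\frac{\zeta(E/\sigma)}{\sqrt{2\pi\alpha\ep}}\,e^{iS(E)/\ep}.
\]
Since $\operatorname{Im}S\ge0$, we have $\|\xi\|_1\le C\Theta$ and $\|\xi\|_2^2\le C\sigma/\ep$. Superpose the solutions of Lemma \ref{sturm} with this amplitude:
\[
\check f(t)=\int e^{-iEt}\xi(E)f(E)\,dE,\qquad \check u(t)=i\int_{-\infty}^te^{-i(t-t')e}\check f(t')\,dt' .
\]
As $\xi f$ has a square integrable derivative, $\check f$ is integrable and $\check u(t)\in\fh$. In $X^*$ we have $\check u(t)=\int e^{-iEt}\xi(E)u(E)\,dE$. Our approximate solution is
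\[
\widetilde\Psi(t)=(Y_0+sY_s+Y_E\,i\partial_t)\,\check u(t).
\]

\subsubsection*{Step 1: The equation}

We first show
\begin{equation}\label{ubound}
\|\partial_t^k\check u(t)\|\le C\sigma^k\Theta\qquad(k=0,1,2).
\end{equation}
The left hand side is the norm of a sum of three terms $F_t(e)f_n$, where up to a phase
\[
F_t(y)=\int\frac{e^{-iEt}\xi(E)E^l}{y-E-i0}\,dE,\qquad l\ge k .
\]
By Plancherel's theorem $\|F_t\|_2^2\le C\sigma^{2k+1}/\ep$. For $y\ge4\sigma$ we have $|F_t(y)|\le C\sigma^k\Theta/y$. Together with \eqref{dens} this gives \eqref{ubound}. In particular
\begin{equation}\label{lead}
\widetilde\Psi(t)=Y_0\check u(t)+o(1)\qquad\text{on }[t_i,t_f].
\end{equation}

Next put
\[
d(t)=\cD_\lin(s,i\partial_t)\check u(t)=\int e^{-iEt}\xi(E)\,\cD_\lin(s,E)u(E)\,dE .
\]
For $|s|,|E|\le C\sigma$, Lemma \ref{sturm} gives $\cD_\lin(s,E)u(E)=(s-z(E))V_su_0+O(\sigma^2)$. One integration by parts turns $\int e^{-iEt}\xi\,(s-z)\,dE$ into a multiple of
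\[
\frac{\sqrt\ep}{\sigma}\int\zeta'(E/\sigma)\,e^{i(S(E)-Es)/\ep}\,dE .
\]
This is smaller than any power of $\ep$ for $t\ge t_i$. Indeed, for $E\ge\sigma$ the exponential is bounded by $\exp(-c\sigma^{5/2}/\ep)$. For $E\le-\sigma$ the phase is real, $|z-s|\ge c\sigma$, and each further integration by parts gains $\ep/\sigma^2$. Hence $\|d(t)\|\le C\sigma^2\Theta$ on $[t_i,t_f]$. The same bound holds for $\partial_td$, since the derivative produces a factor $E$ or the term $\ep V_s\check u$.

Let $Z=J\tau_E^{-1}$. By Lemma \ref{reduce}(a), the bounded operator $(K(s)-E)Y_\lin-Z_\lin\cD_\lin$ is $O(s^2+E^2)$. It is a quadratic polynomial in $E$, so its coefficients are $O(s^2)$, $O(s)$ and $O(1)$. Substitute $i\partial_t$ for $E$. Commuting $\partial_t$ with $s$ produces terms of order $\ep\le\sigma^2$. With \eqref{ubound} we get
\[
(K(s)-i\partial_t)\widetilde\Psi=Z_\lin(s,i\partial_t)\,d+O(\sigma^2\Theta)=O(\sigma^2\Theta).
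\]
The integral of this error over $[t_i,t_f]$ is $O(\sigma^4\ep^{-3/2})=O(\ep^{1/18})$. By Duhamel's formula, $\widetilde\Psi$ is within $o(1)$ of an exact solution on this interval.

\subsubsection*{Step 2: The state at $t_f$}

Define $v=i\int_{\mathbb R}e^{ite}\check f(t)\,dt$, that is
\begin{equation}\label{v}
v=2\pi i\,\xi(e)\,(f_0+ef_1+ie^{3/2}f_2).
\end{equation}
Its spectral measure for $e$ is supported in $[0,2\sigma]$. By Lemma \ref{sturm} its density is
\[
(1+o(1))\,\zeta(E/\sigma)^2\;\frac{2\gamma}{\alpha\ep}\,E^{3/2}\exp\Big(-\frac{4\gamma}{5\alpha\ep}E^{5/2}\Big).
\]
This proves \eqref{law}. In particular $\|v\|\to1$.

For $t\ge t_f$ we have $|z(E)-s|\ge s/2$ on the support of $\xi$. The second derivative of $E^{3/2}$ is locally integrable, so we may integrate by parts twice. For $l=0,1,3/2$ this gives
\[
\Big|\int e^{-iEt}\xi(E)E^l\,dE\Big|\le C\ep^{3/2}\sigma^{-1}s^{-2}.
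\]
The norm of this function in $L^2(t_f,\infty)$ is at most $C\ep\sigma^{-5/2}\to0$. By Plancherel's theorem and \eqref{dens}, $\check u(t_f)=e^{-it_fe}v+o(1)$.

The momenta in $v$ shrink to zero. Hence $e^{-it_fe}v$ tends weakly to zero, and $\tau_0$ and $\chi$ act on it as $1+o(1)$. Since $\tR$ and $L$ are compact, \eqref{Y} and \eqref{lead} give
\begin{equation}\label{end}
\widetilde\Psi(t_f)=J(0)\,e^{-it_fe}v+o(1),\qquad \|\widetilde\Psi(t_f)\|\to1 .
\end{equation}

\subsubsection*{Step 3: The state at $t_i$}

By Steps 1 and 2, $\|\widetilde\Psi(t_i)\|\to1$. We compute the overlap with $\Psi_c$. By \eqref{Y}, $Y_0^*\Psi_c\in u_0+X$. For $f\in X$, \eqref{G} gives
\[
\la u_0,G(E)f\ra=E^{-1}\la f_0,(G(E)-G_0)f\ra=\la u_0,G_0f\ra+O(|E|^{1/2}).
\]
Since $\la\Psi_c,Y_0u_0\ra=1$ and $\sigma^{1/2}\Theta\to0$, we obtain
\[
\la\Psi_c,\widetilde\Psi(t_i)\ra=\int e^{-iEt_i}\xi(E)\,dE+o(1).
\]
With $E=\sqrt\ep\,y$ the integral becomes
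\[
\frac1{\sqrt{2\pi\alpha}}\int\zeta\Big(\frac{\sqrt\ep\,y}{\sigma}\Big)\exp\Big(iT_0y+\frac{iy^2}{2\alpha}-\frac{2\gamma}{5\alpha}\ep^{1/4}y^{5/2}\Big)\,dy .
\]
For large $y_0$, one integration by parts bounds the contribution of $|y|\ge y_0$ by $C/y_0$, uniformly in $\ep$. So the expression converges to a Fresnel integral of modulus one. Thus $\widetilde\Psi(t_i)$ equals $\Psi_c$ up to a phase and $o(1)$.

We combine this with \eqref{before}, Step 1 and \eqref{end}, and let $T_0$ tend to infinity slowly enough as $\ep\to0$. After absorbing a phase in $v$, the solution of \eqref{SE} satisfies
\begin{equation}\label{attf}
\Psi(t_f)=J(0)\,e^{-it_f(m_g+e)}v+o(1).
\end{equation}

\subsection{Control of $\Psi(t)$ for $t\ge t_f$}

Let $k=\ep^{1/5}$. By \eqref{v} and dominated convergence,
\begin{equation}\label{profile}
\hat v(p)=k^{-3/2}\,\vartheta(p/k)\,\exp\Big(\frac{ie(p)^2}{2\alpha\ep}\Big)
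\end{equation}
up to $o(1)$ in $L^2$. The profile $\vartheta\in L^2(\mathbb R^3)$ is a fixed linear function of $\Psi_c$. By Lemma \ref{loc}(b), changing $v$ by a small amount in norm changes the sum in \eqref{out} by a small amount for all $t$. It is therefore enough to show that, for $v$ of the form \eqref{profile} with a fixed $\vartheta\in C_c^\infty$, this sum stays within $o(1)$ of an exact solution for $t\ge t_f$.

Put $v(t)=e^{-it(m_g+e)}v$. Up to a constant and a phase,
\[
v(t,x)=k^{3/2}\int\vartheta(q)\exp\Big(ikx\cdot q-ik^2t\Big[\frac{e(kq)}{k^2}-\frac{e(kq)^2}{2\alpha\ep tk^2}\Big]\Big)\,dq .
\]
For $t\ge t_f$ we have $k^2/(\ep t)\le C\ep^{2/5}/\sigma\to0$. So the square bracket converges, with all derivatives on $\operatorname{supp}\vartheta$ and uniformly in $t$, to a nondegenerate quadratic form. The method of stationary phase gives
\begin{equation}\label{sup}
\|v(t)\|_\infty\le C(kt)^{-3/2}\qquad(t\ge t_f).
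\end{equation}

About $\Phi_i(t)$ we need only an energy bound. The derivative of $\|H_{g,\mu(\ep t)}\Phi_i(t)\|$ is at most $\ep|\mu'|\,\|W\|$. Hence $\|(N+1)\Phi_i(t)\|\le C$ for all $t$. By \eqref{comm},
\[
(H_{g,\mu}-i\partial_t)\,b^*(v_i(t))\Phi_i(t)=\sum_xv_i(t,x)\big(r_x+\mu[W_g,b_x^*]\big)\Phi_i(t).
\]
The right hand side contains the whole interaction of the electron with the potential and with all other particles. By Lemma \ref{loc}(a) its norm is at most $C\|v(t)\|_\infty$. By \eqref{sup},
\[
\int_{t_f}^\infty\|v(t)\|_\infty\,dt\le Ck^{-3/2}t_f^{-1/2}\le C\big(\ep^{2/5}/\sigma\big)^{1/2}\to0 .
\]
Duhamel's formula and \eqref{attf} now give \eqref{out}. This proves Lemma \ref{emit}.\qed

\subsection{End of the proof}

The statements on $\lambda_c=\mu_2$ and $\lambda_c'=\mu_1$ are Lemma \ref{crit}(c). We return to the original time variable. This multiplies $v$ by a function of $e$ of modulus one and does not affect \eqref{law}.

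Choose $E\in(0,m)$ with $(\lambda_0-\kappa)\cM(E)<1$. For $0\le\mu\le\lambda_0-\kappa$ no level of $D+\mu A$ meets $E$. So the sea filled up to $E$ is neutral, and it is the unique ground state of $H_{0,\mu}-EQ$, with a uniform gap. By Lemma \ref{dress}, for small $g$ the operator $H_{g,\mu}$ has a simple isolated ground state in the neutral sector $\cH_2$ for all these $\mu$. At $\mu=0$ it is $\Omega$. At $\mu=\lambda_0-\kappa$ it is close to $\cN_2$ by Lemma \ref{first}, so by continuity it lies in $\cH_2^+$ throughout. With Lemma \ref{crit}(a) we conclude that the ground state of $\cH_2^+$ is simple and isolated for all $0\le\mu<\lambda_c$.

If $\lambda<\lambda_c$, the adiabatic theorem shows that $\Psi^\ep$ follows this ground state back to $\Omega$. Thus $p_\ep(\lambda)\to0$.

If $\lambda>\lambda_c$, then $\Psi^\ep$ follows the ground state until $\mu=\lambda_0-\kappa$. Lemma \ref{emit} with $j=2$ gives (b), with $c_*=4\gamma/(5\alpha)$. Since $b(u)\Omega=0$, the sum in (b) is orthogonal to $\Omega$. Thus $p_\ep(\lambda)\to1$, and (a) is proved.

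The solutions $\Phi_i(t)$ start in the ground state doublet of $\cH_1^+$. By Lemma \ref{crit}(a) with $j=1$, this doublet is isolated for $\lambda_0-\kappa\le\mu<\lambda_c'$. For $\lambda<\lambda_c'$ the adiabatic theorem gives the first part of (c). For $\lambda>\lambda_c'$ it brings $\Phi_i(t)$ to a fixed coupling between $\lambda_c$ and $\lambda_c'$, and Lemma \ref{emit} with $j=1$ gives the second part.\qed

\end{document}
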